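\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{propA}{Proposition A}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bK}{\mathbf K}
\newcommand{\bI}{\mathbf I}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Camassa--Holm equation]{A Constrained Equilibrium Problem and the Universal Long Time Behaviour of the Camassa--Holm Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every global classical solution of the Camassa--Holm equation whose momentum has a finite second moment leaves a universal self-similar wake behind its train of peakons. The wake has length of order $t^{1/3}$, consists of a linear ramp followed by a modulated periodic wave, and depends on the initial data only through two Casimirs. We also obtain the asymptotic law of motion of the fluid particles.
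\end{abstract}

\maketitle

\section{Introduction}

The Camassa--Holm (CH) equation \cite{CH}
\[
m_t+um_x+2u_xm=0,\qquad m=u-u_{xx},\tag{1.1}
\]
is an integrable shallow water equation whose solitons are the peakons $ce^{-|x-ct|}$. A smooth decaying solution exists for all $t>0$ precisely when no positive momentum lies to the left of negative momentum \cite{CE}, \cite{Con}, \cite{M1}. The trajectories $q(\xi,t)$ of the fluid particles were expressed through Fredholm determinants by McKean \cite{M2}. For positive momentum, Li \cite{L1} obtained them from a factorization in the Hilbert--Schmidt group, which exhibits (1.1) as an infinite dimensional Toda flow.

One would like to learn from such formulas what happens as $t\to\infty$. The answer is known for finitely many peakons \cite{BSS} and for some infinite families of them \cite{L2}, \cite{CEK}. McKean's conjecture that a general solution splits into a train of peakons was proved by Eckhardt and Teschl \cite{ET1}, \cite{ET2}. (See also \cite{E}, and \cite{Mo} for asymptotic stability.) This resolution holds up to an error $o(1)$, so in the region $x=o(t)$ it only says that $u\to0$. Something must remain there. Indeed, if $m^\pm$ are the positive and negative parts of $m$, the Casimirs
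\[
L_\pm=\int_\R\sqrt{m^\pm(x,t)}\,dx
\]
are conserved, whereas the momentum of a peakon is a point mass and contributes nothing to them. As far as we know, neither the fate of these invariants nor the long time motion of the particles which carry them has been determined.

Our goal is to settle both questions for all global classical solutions whose initial momentum $m_0$ satisfies $\int(1+x^2)|m_0|\,dx<\infty$. This includes the whole class of \cite{L1}. By the symmetry $u(x,t)\mapsto-u(-x,t)$ it is enough to describe $x>0$. Suppose $L=L_+>0$, and put
\[
N=(L^2t)^{1/3},\qquad w_0(\xi)=\int_{-\infty}^\xi\sqrt{m_0^+(y)}\,dy .
\]
We prove (Theorem 4.4) that every particle with $0<w_0(\xi)<L$ obeys
\[
q(\xi,t)\sim Q\big(w_0(\xi)/L\big)\,(L^2t)^{1/3},
\]
where the function $Q$ is the same for all solutions. It equals $3(w/2)^{2/3}$ for $w\le1/\sqrt2$, and it is given by elliptic integrals for $1/\sqrt2<w<1$. In Eulerian variables there are three regimes (Theorems 4.5 and 4.6).
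\begin{itemize}
\item For $0<x<\frac32N$, both $u$ and $m$ are asymptotic to the ramp $x/(3t)$. The ramp holds the fraction $1/\sqrt2$ of the Casimir.
\item For $x=NX$ with $X>\frac32$, the solution is locally a smooth periodic travelling wave of size $t^{-2/3}$, with parameters given explicitly in terms of $X$. This zone holds the rest of the Casimir.
\item For $x\gg N$, the wave has separated into peakons of height $x/t$, and we find their density.
\end{itemize}
In the first two regimes the convergence is strong at the level of the momentum, in the mean over $X$ and up to the phase of the wave. In the third it is uniform.

We proceed in the following order. Section 2 solves a problem in potential theory which defines the universal profile. Section 3 shows that this problem governs the Fredholm determinants of the Lax operator. Section 4 deduces the Lagrangian and the Eulerian asymptotics. A high energy estimate is proved in the appendix.

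We end with a word on related work. For the CH equation with a linear dispersion term there is continuous spectrum, and the asymptotics follow from a Riemann--Hilbert problem \cite{BKST}. Here the spectrum is discrete, and our starting point is the coupling relation of \cite{ET2}. Constrained equilibrium problems go back to Lax and Levermore \cite{LL}; see \cite{Ra} and \cite{DM} for discrete orthogonal polynomials and the Toda lattice. The passage from zero distributions to local waves adapts an argument of Kotani \cite{Ko}, and the conclusion is in the spirit of \cite{Si}. Modulated periodic waves of (1.1) are studied in \cite{AG}, and our second regime is comparable to the collisionless shock region of the KdV equation \cite{DVZ}. Ramps were observed numerically for related equations in \cite{HS}.

\section{A constrained equilibrium problem}

In this section we construct the limiting profile. Fix $L_\pm\ge0$, and let $\sigma$ be the measure on $\R$ given by
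\[
d\sigma(s)=\frac{L_\pm\,ds}{2\pi\sqrt{|s|}}\qquad\text{for }\pm s>0 .
\]
For a measure $0\le\nu\le\sigma$ we set
\[
g_\nu(z)=\int\log\Big(1-\frac zs\Big)d\nu(s)\quad(z\in\C_+),\qquad
U_\nu(z)=\int\log\Big|1-\frac zs\Big|\,d\nu(s)\quad(z\in\C).
\]
The function $U_\nu$ is continuous and subharmonic, and $|U_\nu(z)|\le C|z|^{1/2}$. Also $g_\sigma=L_+\sqrt{-z}+L_-\sqrt z$. Given $X\in\R$, define
\[
D(s)=2U_\nu(s)-X+\frac1{2s}-2L_+\sqrt{\max(-s,0)},\qquad s\in\R\setminus\{0\}.\tag{2.1}
\]
We call $\nu$ an \emph{equilibrium measure} for $X$ if
\[
\nu=\sigma\ \text{ on }\{D>0\},\qquad \nu=0\ \text{ on }\{D<0\}.\tag{2.2}
\]
Since $\sigma$ has infinite mass, the usual energy argument for uniqueness does not apply directly. We use instead the Alt--Caffarelli--Friedman formula (\cite{ACF}, \cite[Chapter 2]{PSU}). It states that if $f_1,f_2\ge0$ are continuous and subharmonic in $\C$, vanish at $0$, and satisfy $f_1f_2=0$, then
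$r^{-4}\int_{|z|<r}|\nabla f_1|^2\int_{|z|<r}|\nabla f_2|^2$ is nondecreasing in $r$.

\begin{proposition}
For each $X$ there is at most one equilibrium measure.
\end{proposition}

\begin{proof}
Let $\nu,\tilde\nu$ be two of them and let $U=U_\nu-U_{\tilde\nu}$. Since $D$ and $\tilde D$ tend to $\pm\infty$ as $s\to0\pm$, we have $\nu=\tilde\nu$ near $0$. Thus $U$ is harmonic near $0$ and off $\R$. If $U(s)>0$ at a real point, then $D(s)>0$ or $\tilde D(s)<0$, and in both cases $\nu\ge\tilde\nu$ near $s$. Hence $\max(U,0)$ is subharmonic, and likewise $\max(-U,0)$.

By Caccioppoli's inequality, their Dirichlet integrals over $|z|<r$ are $O(r)$. The monotone quantity above therefore tends to $0$ as $r\to\infty$, so one of the two functions vanishes identically. Then $U$ has an extremum at $0$. It follows that $U=0$ near $0$, and hence everywhere.
\end{proof}

For the rest of the section we take $L_+=1$. For $0<\gamma<\beta<\alpha$ and $b\in\R$, put
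\[
R(v)=(v-\alpha)(v-\beta)(v-\gamma)=v^3-e_1v^2+e_2v-e_3,\qquad P(v)=3v^2-\tfrac32e_1v+b,
\]
and consider the conditions
\[
\int_\gamma^\beta\frac{P\,dv}{\sqrt R}=0,\qquad
\int_\gamma^\beta\frac{P\,dv}{\sqrt{vR}}=0,\qquad
\int_\beta^\alpha\frac{P\,dv}{\sqrt{-R}}=4.\tag{2.3}
\]

\begin{proposition}
For each $\tau\in(0,1)$, (2.3) has exactly one solution with $(\beta-\gamma)/(\alpha-\gamma)=\tau$. It depends continuously on $\tau$, and $P$ has two simple zeros in $(\gamma,\beta)$. As $\tau\to0$, $(\alpha,\beta,\gamma)\to(2,1,1)$. As $\tau\to1$, $\alpha\to\infty$ and $\gamma/\beta\to0$.
\end{proposition}

\begin{proof}
The first two conditions are homogeneous, so we begin by solving them with $\alpha-\gamma=1$. In the variable $y=v-\gamma$,
\[
P/3=y^2-\tfrac12(1+\tau-\gamma)y+\text{const}.
\]
Give $(0,\tau)$ the probability density proportional to $(y(\tau-y)(1-y))^{-1/2}$, with distribution function $\mathsf F$. The first condition fixes $b$. The second then says that $\operatorname{Cov}(P,f)=0$, where $f=(\gamma+y)^{-1/2}$. By Hoeffding's formula,
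\[
\operatorname{Cov}(P,f)=\iint P'(y)f'(\tilde y)\,\mathsf H(y,\tilde y)\,dy\,d\tilde y,\qquad
\mathsf H=\mathsf F(\min(y,\tilde y))\big(1-\mathsf F(\max(y,\tilde y))\big).
\]
So the second condition reads
\[
\gamma+4\bar y(\gamma)=1+\tau,\tag{2.4}
\]
where $\bar y(\gamma)\in(0,\tau)$ is the mean of $y$ for the weight $\int\mathsf H(y,\tilde y)(\gamma+\tilde y)^{-3/2}d\tilde y$. The single-pair kernel $\mathsf H$ and the kernel $(\gamma+\tilde y)^{-3/2}$ are totally positive of order two. Hence so is their composition, and $\bar y$ is nondecreasing in $\gamma$.

As $\gamma\to0$, we have $\mathbb Ef\to\infty$ while $\mathbb E(yf)$ stays bounded. Therefore
\[
2\bar y=\operatorname{Cov}(y^2,f)/\operatorname{Cov}(y,f)\to\mathbb Ey^2/\mathbb Ey\le\tau .
\]
The left side of (2.4) is thus less than $1+\tau$ for small $\gamma$, and it increases strictly to $\infty$. So (2.4) has a unique root, which is continuous in $\tau$. Being orthogonal to $1$ and to the monotone function $f$, the polynomial $P$ changes sign at two points $0<y_1<y_2<\tau$. In particular, the third integral $I$ in (2.3) is positive. It is homogeneous of degree $3/2$, so exactly one dilation makes it equal to $4$.

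We compute the limits before this dilation. As $\tau\to0$, (2.4) gives $\gamma\to1$, and $I\to\int_0^13y(1-y)^{-1/2}dy=4$. As $\tau\to1$, our probability measure concentrates at $y=1$. Since $\mathbb EP=0$, this forces $P|_{y=1}\to0$. Hence $I\to0$ and $y_2\to1$, and $\gamma=1+\tau-2y_1-2y_2\to0$.
\end{proof}

To the solution of (2.3) we attach the numbers
\[
X=\frac{3\alpha}2-\frac12\int_\alpha^\infty\Big(\frac P{\sqrt{vR}}-3\Big)dv,\qquad
\Omega=1-\frac14\int_0^\gamma\frac{P\,dv}{\sqrt{-R}}.\tag{2.5}
\]
For $0<X\le\frac32$ we put instead
\[
\alpha=4X/3,\qquad\beta=\gamma=2X/3,\qquad\Omega=2(X/3)^{3/2}.\tag{2.6}
\]

\begin{theorem}
(a) The map $\tau\mapsto X$ is a homeomorphism of $(0,1)$ onto $(\frac32,\infty)$. Together with (2.6), it makes $\alpha,\beta,\gamma,\Omega$ continuous functions of $X>0$, with $\Omega(0+)=0$ and $\Omega(\infty)=1$.

(b) For $X>0$ the equilibrium measure $\nu_X$ exists, is carried by $(0,\infty)$, and differs from $\sigma$ there. The zero set of $D$ is $\Sigma_X=[1/\alpha,1/\beta]\cup[1/\gamma,\infty)$, and
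\[
U_{\nu_X}(-\kappa^2)=(1-\Omega(X))\kappa+O(1),\qquad\kappa\to\infty.\tag{2.7}
\]
\end{theorem}

\begin{proof}
Let $k=\sqrt z$ for $z\in\C_+$. We shall construct a holomorphic function $F$ on $\C_+$, continuous up to $\R\setminus\{0\}$, with the following properties:
\begin{itemize}
\item $F=\frac1{2z}-X+o(1)$ at $0$, and $F=-2i(1-\Omega)k+O(1)$ at $\infty$;
\item $F$ is real on the negative axis;
\item $\varrho=-\frac12\,d(\Im F)/dk$ takes values in $[0,1]$ on the positive axis.
\end{itemize}
Let $\sigma_+$ be the restriction of $\sigma$ to $(0,\infty)$ and put $\nu=\varrho\sigma_+$. Schwarz reflection and Liouville's theorem then give
\[
F(z)=2g_\nu(z)-X+\frac1{2z}.\tag{2.8}
\]
Thus (2.7) holds and $D=\Re F$ for $s>0$. For $s<0$ we have $U_\nu(s)\le\sqrt{|s|}$, so $D<0$ there provided $X>0$. It will remain to check (2.2) on the positive axis.

For $X\le\frac32$ take
\[
F=-2ik+\frac{(1-\alpha z)^{3/2}}{2z}.
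\]
On $(0,1/\alpha)$ we have $\varrho=1$ and $\Re F>0$. On $[1/\alpha,\infty)$ we have $\Re F=0$ and $\varrho=1-\Omega\sqrt{1-r}\,(1+2r)$, where $r=1/(\alpha s)$. The maximum of $\sqrt{1-r}\,(1+2r)$ on $[0,1]$ is $\sqrt2$, and $\Omega\le1/\sqrt2$. So $0\le\varrho\le1$, and (b) follows in this case.

Now take a solution of (2.3). Let $v=1/z$, which lies in the lower half plane, and choose $\sqrt R>0$ for $v>\alpha$. Write $k_\alpha=\alpha^{-1/2}$, and similarly $k_\beta,k_\gamma$. Define
\[
h=-2i-\frac12\int_\alpha^v\frac{P\,dv}{\sqrt R},\qquad F=-2ik_\alpha+\int_{k_\alpha}^kh\,dk .
\]
From (2.3) and the position of the zeros of $P$ we read off the boundary values.
\begin{itemize}
\item On $(0,k_\alpha)$, $\varrho=1$ and $\Re h<0$, so $\Re F>0$.
\item On $[k_\alpha,k_\beta]$, $\Re F=0$, and $\varrho$ decreases from $1$ to $0$.
\item On $(k_\beta,k_\gamma)$, $h$ is real, so $\varrho=0$. It vanishes at both ends, and is first negative and then positive. Moreover $\int h\,dk=-\int k\,dh=0$ over this interval. Hence $\Re F<0$ inside it.
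\item On $[k_\gamma,\infty)$, $\Re F=0$, and $\varrho$ increases from $0$ to $1-\Omega$.
\item For $z<0$, $h$ is purely imaginary.
\end{itemize}

At $v=\infty$ we have $P/\sqrt R=3v^{1/2}+O(v^{-3/2})$. Thus $h+2i+k^{-3}$ is a constant plus an odd power series in $k$. The constant is real by the first item and imaginary by the last, so it is zero. It follows that $F+2ik-\frac1{2z}$ is a real power series in $z$, and $F$ is real for $z<0$. The function $F-kh$ vanishes at $k_\alpha$ and has differential $\frac12P\,dv/\sqrt{vR}$. This identifies the constant term of $F$ at $0$ as $-X$, with $X$ as in (2.5).

Since $h$ is analytic at $v=0$, we have $F=-2i(1-\Omega)k+c+O(1/k)$ at infinity. Here $c$ is real, because $F$ is real for $z<0$. Consequently
\[
\int_0^\infty\big(\varrho-(1-\Omega)\big)\,dk=0 .
\]
This is impossible if $\Omega\le0$. Hence $\Omega>0$ and $0\le\varrho\le1$. The integrand is negative beyond $k_\gamma$, so we also obtain $(1-\Omega)k_\gamma\le k_\beta$. Next, $\sigma_+-\nu$ is carried by $[1/\alpha,\infty)$, so $U_\nu(1/\alpha)=-U_{\sigma_+-\nu}(1/\alpha)\ge0$. Since $D(1/\alpha)=0$, we have shown that
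\[
X\ge\alpha/2,\qquad 0<1-\Omega\le\sqrt{\gamma/\beta}.\tag{2.9}
\]
In particular $X>0$, and $\nu$ is the equilibrium measure for $X$.

By Proposition 2.1, $X$ determines $\nu$, hence $\Sigma_X$, hence $\tau$. So the continuous map $\tau\mapsto X$ is injective. As $\tau\to0$ we have $P\to3(v-1)^2$, and (2.5) gives $X\to\frac32$ and $\Omega\to1/\sqrt2$, in agreement with (2.6). As $\tau\to1$, (2.9) gives $X\to\infty$ and $\Omega\to1$.
\end{proof}

We denote the function (2.8) by $F_X$. It remains to introduce the waves. For $X>\frac32$, let $V_X(y)$ be the smooth periodic solution of
\[
(V')^2=R(V)/V
\]
which oscillates between $\gamma$ and $\beta$, with $V_X(0)=\gamma$. Its period $\ell(X)=2\int_\gamma^\beta\sqrt{v/R}\,dv$ tends to $2\pi$ as $X\downarrow\frac32$. For $X\le\frac32$ we put $V_X\equiv\gamma$ and $\ell(X)=2\pi$. Define
\[
\fu_X=\frac{e_1}4-\frac{V_X}2,\qquad \fm_X=\fu_X-\fu_X''=\frac{e_3}{4V_X^2}.\tag{2.10}
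\]
Then $\fu_X$ is the profile of a travelling wave of (1.1) with speed $e_1/4$. For $X\le\frac32$ it is the constant $X/3$. We write $\langle\cdot\rangle$ for the mean over a period.

\section{Asymptotics of the Fredholm determinants}

From now on we assume that
\begin{itemize}
\item[(i)] $u_0\in H^3(\R)$ and $\int(1+x^2)|m_0|\,dx<\infty$;
\item[(ii)] there are no points $x<y$ with $m_0(x)>0>m_0(y)$.
\end{itemize}
By \cite{CE} and \cite{Con}, (1.1) has a global solution in $C([0,\infty);H^3)\cap C^1([0,\infty);H^2)$. The flow defined by $\dot q=u(q,t)$, $q(\xi,0)=\xi$, consists of increasing diffeomorphisms and satisfies $m(q,t)q_\xi^2=m_0$. In particular
\[
\int_{-\infty}^{q(\xi,t)}\sqrt{m^+(y,t)}\,dy=w_0(\xi).\tag{3.1}
\]
If $m_0$ changes sign, we fix $\xi_0$ with $m_0\le0$ to its left and $m_0\ge0$ to its right, and we put $q_0(t)=q(\xi_0,t)$. Otherwise we take $\xi_0=0$.

We shall use that $\|m(\cdot,t)\|_{L^1}$ is bounded. Indeed, (1.1) can be written as $m_t+(um+\frac12(u^2-u_x^2))_x=0$, so $\int m\,dx$ is constant. If $m_0$ changes sign, then also $\frac d{dt}\int_{q_0}^\infty m\,dx=\frac12(u^2-u_x^2)(q_0,t)\le0$, because
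\[
u+u_x=\int_x^\infty e^{x-y}m\,dy,\qquad u-u_x=\int_{-\infty}^xe^{y-x}m\,dy.\tag{3.2}
\]

We next recall the spectral theory of
\[
-f''+\tfrac14f=\lambda mf\tag{3.3}
\]
for integrable $m$; see \cite{ET1}. Equip $H^1(\R)$ with the inner product $(f,g)=\int(f'g'+\frac14fg)\,dx$. Evaluation at $x$ is represented by the unit vector $e_x=e^{-|\cdot-x|/2}$. The relation $(\bK f,g)=\int mfg\,dx$ defines a self-adjoint trace class operator $\bK$. For $m>0$ it is unitarily equivalent to twice the Lax operator of \cite{L1}. Its nonzero eigenvalues $1/\lambda_n$ are simple, and we denote the normalized eigenfunctions by $\psi_n$.

Let $\varphi_\pm=e^{\mp x/2}\Phi_\pm(\lambda,x,t)$ be the solutions of (3.3) with $\Phi_\pm\to1$ as $x\to\pm\infty$. Thus
\[
\Phi_+'(x)=\lambda\int_x^\infty e^{x-y}m(y)\Phi_+(y)\,dy.\tag{3.4}
\]
Their Wronskian is $\Delta(\lambda)=\det(\bI-\lambda\bK)=\prod(1-\lambda/\lambda_n)$. Similarly, $\Phi_+$ and $\Phi_-$ are the Fredholm determinants of the compressions of $\bK$ to the functions supported in $[x,\infty)$ and in $(-\infty,x]$. These two subspaces span $e_x^\perp$, and
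\[
G(\lambda,x,t):=\frac{\Phi_+\Phi_-}\Delta=\big((\bI-\lambda\bK)^{-1}e_x,e_x\big),\qquad(\bK e_x,e_x)=2u(x,t).\tag{3.5}
\]
By the min-max principle, the zeros interlace: between $0$ and any real $\lambda$, the product $\Phi_+\Phi_-$ has as many zeros as $\Delta$, or one fewer. Taking residues in (3.5), we get
\[
\psi_n(x,t)^2=\frac{|\Phi_+\Phi_-|(\lambda_n,x,t)}{|\lambda_n\Delta'(\lambda_n)|},\qquad
|\lambda_n\Delta'(\lambda_n)|=\|\varphi_+(\lambda_n)\|\,\|\varphi_-(\lambda_n)\|.\tag{3.6}
\]

The Lax pair of \cite{CH} gives
\[
\partial_t\varphi_\pm=-\Big(u+\frac1{2\lambda}\Big)\varphi_\pm'+\Big(\frac{u_x}2\mp\frac1{4\lambda}\Big)\varphi_\pm,\tag{3.7}
\]
since the difference of the two sides solves (3.3) and is $o(e^{\mp x/2})$ at $\pm\infty$. Hence $\Delta$ is independent of $t$, and there are constants $c_n\ne0$ with
\[
\Phi_+(\lambda_n,x,t)=c_n\,e^{x-t/(2\lambda_n)}\,\Phi_-(\lambda_n,x,t).\tag{3.8}
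\]
This is the coupling relation of \cite{ET2}. Universality comes from the fact that its data depend, to leading order, only on $L_\pm$.

\begin{proposition}
The number of $\lambda_n$ between $0$ and $\pm\lambda$ is $(L_\pm/\pi+o(1))\sqrt\lambda$ as $\lambda\to\infty$. As $\lambda_n\to\pm\infty$,
\[
\log|c_n|=(\mp L_\mp+o(1))\sqrt{|\lambda_n|},\qquad
\log|\lambda_n\Delta'(\lambda_n)|\ge(L_\mp-o(1))\sqrt{|\lambda_n|}.
\]
Moreover, for all $n,x,t$,
\[
\psi_n(x,t)^2\le\exp\Big(C\sqrt{|\lambda_n|}-\Big|x-\frac t{2\lambda_n}\Big|\Big).\tag{3.9}
\]
\end{proposition}

\begin{proof}
Apply Proposition A of the appendix at $t=0$ on both sides of $\xi_0$, using the symmetries $x\mapsto-x$ and $(m,\lambda)\mapsto(-m,-\lambda)$ of (3.3). Interlacing gives the first assertion.

Let $\rho_\pm=(|\varphi_\pm|+|\varphi_\pm'|)(\lambda_n,\xi_0,0)$. As $\lambda_n\to+\infty$, we have $\log\rho_+=o(\sqrt{\lambda_n})$ and $\log\rho_-=(L_-+o(1))\sqrt{\lambda_n}$. As $\lambda_n\to-\infty$, the subscripts are interchanged. Now $|c_n|=\rho_+/\rho_-$. Also $\rho_\pm\le C|\lambda_n|\,\|\varphi_\pm\|$, because $\varphi_\pm=\lambda_n\int e^{-|\cdot-y|/2}m_0\varphi_\pm\,dy$. With (3.6), this gives the second assertion.

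Finally, interlacing yields $|\Phi_\pm(\lambda)|\le\prod(1+|\lambda/\lambda_n|)\le e^{C\sqrt{|\lambda|}}$ for all $x,t$. So (3.9) follows from (3.6) and (3.8).
\end{proof}

We need two facts about a sequence of subharmonic functions which is locally bounded above \cite[Theorem 4.1.9]{H}. Unless it tends to $-\infty$, a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function. If the limit is continuous, the members of the subsequence exceed it by at most $o(1)$, locally uniformly.

\begin{theorem}
Let $N=t^{1/3}\to\infty$ and $x/N\to X\in\R$. Then the equilibrium measure $\nu$ for $X$ exists, and the following hold.

(a) The measures which give mass $1/N$ to each zero of $z\mapsto\Phi_\pm(N^2z,x,t)$ converge vaguely to $\nu^+=\nu$ and $\nu^-=\sigma-\nu$. Moreover $N^{-1}\log\Phi_\pm(N^2z,x,t)\to g_{\nu^\pm}(z)$ locally uniformly in $\C_+$.

(b) If $\lambda_n/N^2\to s\ne0$, then $\limsup N^{-1}\log\psi_n(x,t)^2\le-|D(s)|$.
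\end{theorem}

\begin{proof}
By interlacing and Proposition 3.1, the sum of the two measures tends to $\sigma$ and gives $[-r,r]$ mass at most $C\sqrt r$. Along a subsequence they converge to measures $\nu^+=\nu$ and $\nu^-=\sigma-\nu$. The mass bound then gives convergence of the logarithms off $\R$. Write $U_\pm=U_{\nu^\pm}$. The functions $N^{-1}\log|\Phi_\pm(N^2z)|$ converge to $U_\pm$ in $L^1_{\rm loc}(\C)$ and are at most $U_\pm+o(1)$. The same holds for $\Delta$ and $U_\sigma$.

Define $D$ by (2.1), and let $\lambda_n/N^2\to s\ne0$. By Proposition 3.1,
\[
\frac1N\log\big|c_ne^{x-t/(2\lambda_n)}\big|\to(U_+-U_--D)(s),\qquad
\frac1N\log|\Delta'(\lambda_n)|\ge U_\sigma(s)-o(1).
\]
Hence (3.8) gives the additional bounds
\[
N^{-1}\log|\Phi_\pm(\lambda_n)|\le U_\pm(s)\mp D(s)+o(1).\tag{3.10}
\]
With (3.6), this proves (b) along the subsequence.

Suppose $D(s_0)>0$. Choose $\varepsilon>0$ and a small disc $B$ about $s_0$ such that $D\ge4\varepsilon$ on $\bar B\cap\R$ and $U_-$ varies by less than $\varepsilon$ on $\bar B$. Let $f(z)=\Phi_+(N^2z)/\Delta(N^2z)$. Then $N^{-1}\log|f|\to-U_-$ in $L^1(B)$ and pointwise off $\R$. The function $f$ has $O(N)$ simple poles in $B$. By (3.10), the sum $f_0$ of their principal parts satisfies
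\[
|f_0(z)|\le|\Im z|^{-1}e^{-N(U_-(s_0)+2\varepsilon)}
\]
for large $N$. So the subharmonic functions $N^{-1}\log|f-f_0|$ also tend to $-U_-$ on $B\setminus\R$. Their positive parts are bounded in $L^1(B)$, and therefore they are locally bounded above. It follows that $-U_-$ is subharmonic in $B$, that is, $\nu^-(B)=0$.

If $D(s_0)<0$, the same argument applied to $\Phi_-/\Delta$ shows that $\nu^+=0$ near $s_0$. Thus $\nu$ satisfies (2.2). By Proposition 2.1 it does not depend on the subsequence.
\end{proof}

\section{Long time behaviour of the Camassa--Holm equation}

In this section we suppose that $L=L_+>0$ and put $N=(L^2t)^{1/3}$. The function $L^{-2}u(x,L^{-2}t)$ is again a solution, with Casimir equal to $1$. We therefore take $L=1$, except in the statements of the three theorems and in the final remark. The letter $J$ denotes a compact interval in $(0,\infty)$.

\begin{proposition}
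(a) For each $r$, $u(x,t)=O(N^{-2})$ uniformly in $|x|\le rN$.

(b) If $m_0$ changes sign, then $q_0(t)=o(N)$.

(c) For large $t$ and $x/N\in J$, we have $m\ge0$ on $[x-1,\infty)$ and $N^2\int_{x-1}^{x+1}m\,dy\le C$.
\end{proposition}

\begin{proof}
(a) By (3.5), $2u=\sum\psi_n^2/\lambda_n$ and $\sum\psi_n^2\le1$. If $\varepsilon$ is small in terms of $r$, then (3.9) gives
\[
\psi_n(x,t)^2\le e^{-N}\qquad\text{for }|\lambda_n|\le\varepsilon N^2,\ |x|\le rN.\tag{4.1}
\]
Since $\sum|\lambda_n|^{-1}<\infty$, the assertion follows.

(b) Suppose $q_0\ge NX$ along a sequence of times, with $X>0$. Then $\Phi_-(\cdot,NX,t)$ has no positive zeros. Hence $\nu_X=\sigma$ on $(0,\infty)$, contrary to Theorem 2.3. The lower bound follows by reflection.

(c) The sign follows from (b). The negative part of $m$ contributes $O(e^{-cN})$ to $u(x)=\frac12\int e^{-|x-y|}m\,dy$, so the bound follows from (a).
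\end{proof}

To study the local shape of the solution, we choose a scale $\Lambda>0$ and write $\lambda=\Lambda z$ and $\hat m=\Lambda m$. We regard $G$ as a function of $z\in\C_+$ and $x$. By (3.5),
\[
G(z,x)=\int\frac{d\mu_x(v)}{1-zv},\qquad 2\Lambda u(x)=\int v\,d\mu_x(v),\tag{4.2}
\]
where the probability measure $\mu_x$ has mass $\psi_n(x)^2$ at $\Lambda/\lambda_n$ and its remaining mass at $0$. Let $M_\pm=\pm\varphi_\pm'/\varphi_\pm$ and $I_\pm=\Im(\bar zM_\pm)$. From (3.3) we obtain
\[
\pm M_\pm'+M_\pm^2=\tfrac14-z\hat m,\qquad 1/G=-M_+-M_-,\qquad G'=(M_+-M_-)G,\tag{4.3}
\]
\[
2GG''-(G')^2+1=(1-4z\hat m)G^2,\tag{4.4}
\]
\[
I_\pm|\varphi_\pm|^2=\Im z\,\Big|\int_x^{\pm\infty}\big(|\varphi_\pm'|^2+\tfrac14|\varphi_\pm|^2\big)dy\Big|.\tag{4.5}
\]

\begin{proposition}
Let $(x_j,t_j,\Lambda_j)$ be a sequence for which $\hat m(x_j+\cdot)$ is bounded in $L^1_{\rm loc}$.

(a) The functions $M_\pm$, $1/I_\pm$, $G$ and $1/G$, evaluated at $(z,x_j+y)$, are bounded locally uniformly in $(z,y)\in\C_+\times\R$. Along a subsequence, $G$ converges locally uniformly and $\hat m(x_j+\cdot)$ converges vaguely to a measure $\fm$.

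(b) Suppose the limit of $G$ is $(1-zV(y))/Y(z)$, where $Y^2=1-e_1z+e_2z^2-e_3z^3$ for some constants $e_1,e_2,e_3$. Then, in the sense of measures,
\[
4V^2\fm=e_3,\qquad V''=V+2\fm-\tfrac12e_1,\qquad(V')^2=V^2-e_1V+e_2-4V\fm.\tag{4.6}
\]
\end{proposition}

\begin{proof}
(a) By Gronwall's inequality on a unit interval, the right side of (4.5) is at least $c(|\varphi_\pm|^2+|\varphi_\pm'|^2)(x)$. Hence $|z||M_\pm|\ge I_\pm\ge c(1+|M_\pm|^2)$. This bounds $M_\pm$ and $1/I_\pm$. Then (4.3) bounds $G$, $1/G$ and $G'$, which gives the compactness.

(b) By (4.4), $G''$ is bounded in $L^1_{\rm loc}$. So $G'$ converges in $L^2_{\rm loc}$, and (4.4) passes to the limit. After multiplication by $Y^2$ it becomes a polynomial identity in $z$, whose coefficients give (4.6).
\end{proof}

We first take $\Lambda=N^2$. Put $Y_X(z)=\sqrt{(1-\alpha z)(1-\beta z)(1-\gamma z)}$, with $Y_X(0)=1$.

\begin{proposition}
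Every sequence $t\to\infty$ has a subsequence with the following property. For almost every $X>0$ there are phases $\theta=\theta(X,t)$ such that
\[
\hat m(NX+y)-\fm_X(y+\theta)\to0,\qquad G(z,NX+y)-\frac{1-zV_X(y+\theta)}{Y_X(z)}\to0,
\]
the first vaguely in $y$ and the second locally uniformly. Furthermore,
\[
\Omega'(X)=\langle\sqrt{\fm_X}\rangle>0.\tag{4.7}
\]
\end{proposition}

\begin{proof}
\emph{Step 1.} We have $1/G=1+(\log(\Phi_-/\Phi_+))'$. So Theorem 3.2 gives, for $0<X_1<X_2$,
\[
\int_{X_1}^{X_2}\frac{dX}{G(z,NX)}\to\Gamma(z):=F_{X_1}(z)-F_{X_2}(z),\tag{4.8}
\]
locally uniformly in $\C_+$. Let $\eta=\Im z$. Differentiating (4.5) in $x$ and the Riccati equations (4.3) in $z$, we find
\begin{align*}
S&:=\sum_\pm\frac{|M_\pm|^2+\frac14}{I_\pm}=\frac2\eta\Re\frac1G+\frac1\eta\Big(\log\frac{I_-}{I_+}\Big)',\\
H&:=\Big(\frac14-M_+M_-\Big)\frac Gz=-\frac12\,\partial_z\frac1G+\Big(\frac{M_+G}z-\frac G2\,\partial_z(M_+-M_-)\Big)'.
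\end{align*}
For $a,a'\in\C_+$ we have $1/\Im a+1/\Im a'\ge4/|a+a'|$. Applying this to the pairs $\bar zM_\pm$ and $-z/M_\pm$, we get $S\ge|G/z|+4|M_+M_-G/z|$. Therefore
\[
0\le|G/z|-\Im(G/z)\le S-4\Im H .
\]
We average this over $[NX_1,NX_2]$. For fixed $z$ the boundary terms are $O(1/N)$, by Propositions 4.1 and 4.2 and Cauchy's estimate. Hence
\[
\limsup_{t\to\infty}\int_{X_1}^{X_2}\Big(\Big|\frac Gz\Big|-\Im\frac Gz\Big)(z,NX)\,dX\le\frac2\eta\Re\Gamma(z)+2\Im\frac{d\Gamma}{dz}.\tag{4.9}
\]
Let $z=s+i\eta$, with $s$ in a compact interval interior to $\Sigma_{X_1}\cap\Sigma_{X_2}$. Then $\Re\Gamma=0$ near this interval on the real axis, so $\Gamma$ continues analytically across it. By Taylor's formula, the right side of (4.9) is $O(\eta)$.

\emph{Step 2.} Regard $\mu_x$ as a point in the compact metrizable space of probability measures on $\R\cup\{\infty\}$. Let $\Pi$ be a weak limit point of the images of Lebesgue measure on $J$ under $X\mapsto(X,\mu_{NX})$. By Theorem 3.2(b) and (4.1), for every $(X,\mu)$ in the support of $\Pi$ the measure $\mu$ is carried by $[0,\gamma]\cup[\beta,\alpha]$. Let $G_\mu$ be its transform as in (4.2). Then $zG_\mu(z)$ maps $\C_+$ into itself, so it has finite nonzero boundary values almost everywhere.

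Apply (4.9) on countably many rectangles in the $(X,s)$ plane, integrate in $s$, and use Fatou's lemma as $\eta\to0$. We find that for $\Pi$-almost every $(X,\mu)$, the argument of $zG_\mu$ equals $\pi/2$ almost everywhere on $\Sigma_X$. This argument is $\pi$ on the negative axis and $0$ on $(0,1/\alpha)$. In the gap $(1/\beta,1/\gamma)$ the function $zG_\mu$ is real and increasing. So there the argument is $\pi$ to the left of some point $1/V$ and $0$ to its right, with $V\in[\gamma,\beta]$.

A bounded harmonic function is determined by its boundary values, and $G_\mu(0)=1$. Hence
\[
G_\mu(z)=\frac{1-zV}{Y_X(z)},\qquad\gamma\le V\le\beta.\tag{4.10}
\]
The set $\mathcal P_X$ of measures satisfying (4.10) is compact and depends continuously on $X$. We have thus shown that $\int_J\operatorname{dist}(\mu_{NX},\mathcal P_X)\,dX\to0$ for every $J$.

\emph{Step 3.} By Fubini's theorem there is a subsequence along which, for almost every $X$ and every $r$,
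\[
\int_{-r}^r\operatorname{dist}(\mu_{NX+y},\mathcal P_X)\,dy\to0 .
\]
For such an $X$, every limit in Proposition 4.2 with $x_j=NX$ has the form (4.10), with a continuous function $V(y)\in[\gamma,\beta]$. Since $\gamma>0$, (4.6) gives
\[
\fm=\frac{e_3}{4V^2},\qquad V''=\frac12\frac d{dV}\frac{R(V)}V,\qquad (V')^2=\frac{R(V)}V .
\]
So $V$ is a translate of $V_X$. This proves the first assertion.

Averaging $1/G$ over long windows in $y$ and comparing with (4.8), we now obtain
\[
F_{X_1}(z)-F_{X_2}(z)=\int_{X_1}^{X_2}\Big\langle\frac{Y_X(z)}{1-zV_X}\Big\rangle\,dX .
\]
Both sides extend to $z=-\kappa^2$. Divide by $2\kappa$ and let $\kappa\to\infty$. By (2.7) and (2.10), the result is $\Omega(X_2)-\Omega(X_1)=\int_{X_1}^{X_2}\langle\sqrt{\fm_X}\rangle\,dX$.
\end{proof}

By (4.7) and Theorem 2.3, $\Omega$ is an increasing homeomorphism of $(0,\infty)$ onto $(0,1)$. Let $Q$ be its inverse. It is given by (2.6) on $(0,1/\sqrt2\,]$ and by (2.3), (2.5) on $(1/\sqrt2,1)$. We can now describe the Lagrangian solution at large times.

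\begin{theorem}
Under assumptions (i) and (ii), if $0<w_0(\xi)<L$, then
\[
\lim_{t\to\infty}\frac{q(\xi,t)}{(L^2t)^{1/3}}=Q\Big(\frac{w_0(\xi)}L\Big).
\]
In particular, $q(\xi,t)\sim3\,(w_0(\xi)/2)^{2/3}\,t^{1/3}$ if $0<w_0(\xi)\le L/\sqrt2$. Moreover, for every $X>0$,
\[
\lim_{t\to\infty}\int_{-\infty}^{NX}\sqrt{m^+(y,t)}\,dy=L\,\Omega(X).\tag{4.11}
\]
\end{theorem}

\begin{proof}
Let $\lambda=-N^2\kappa^2$ with $\kappa>0$ fixed. On any right half line where $m\ge0$, the function $\Phi_+(\lambda,\cdot)$ is positive and nonincreasing, by (3.4). For $X>0$ and large $t$, the zeros of $\Phi_+(\cdot,NX,t)$ are positive. So Theorem 3.2(a) gives
\[
N^{-1}\log\Phi_+(\lambda,NX,t)\to U_{\nu_X}(-\kappa^2).\tag{4.12}
\]

Along the trajectory $x=q(\xi,t)$, and for any fixed negative value of the spectral parameter, (3.2), (3.4) and (3.7) give
\[
\frac d{dt}\log\Phi_+=\frac12\int_x^\infty e^{x-y}m(y)\Big(1-\frac{\Phi_+(y)}{\Phi_+(x)}\Big)dy\ge0 .
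\]
Suppose $q(\xi,t)\ge NX$ along a sequence of times. Then
\[
\log\Phi_+(\lambda,NX,t)\ge\log\Phi_+(\lambda,\xi,0)=N\kappa\,(1-w_0(\xi)+o(1))
\]
by Proposition A. Using (4.12) and letting $\kappa\to\infty$ in (2.7), we get $\Omega(X)\le w_0(\xi)$.

Suppose instead that $q(\xi,t)\le NX$ along a sequence of times. Let $x_1=q(\xi_1,t)$, where $\xi_1=\xi_0$ if $m_0$ changes sign and $\xi_1<\xi$ is arbitrary otherwise. Then $x_1\ge-o(N)$, by Proposition 4.1(b) in the first case and because $u\ge0$ in the second. On $[x_1,\infty)$, the function $A=-\varphi_+'/\varphi_+$ lies between $\frac12$ and $\frac12+|\lambda|\,\|m\|_{L^1}$. It satisfies
\[
2A-\frac{A'}A=A+\frac{\frac14+|\lambda|m}A\ge2N\kappa\sqrt m .
\]
We integrate over $[x_1,NX]$ and use (3.1). This yields
\[
N\kappa\big(w_0(\xi)-w_0(\xi_1)\big)\le\tfrac12NX+\log\Phi_+(\lambda,x_1,t)-\log\Phi_+(\lambda,NX,t)+o(N).
\]
By interlacing and Proposition 3.1, $\log\Phi_+(\lambda,x_1,t)\le N\kappa+o(N)$. Divide by $N\kappa$, let $t\to\infty$, and then let $\kappa\to\infty$. We get $w_0(\xi)-w_0(\xi_1)\le\Omega(X)$. Here $w_0(\xi_1)$ is zero or arbitrarily small, so $w_0(\xi)\le\Omega(X)$.

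The two implications show that $q(\xi,t)/N\to Q(w_0(\xi))$. Finally, (4.11) follows from (3.1).
\end{proof}

Formulas (4.7) and (4.11) say that the weak limit of Proposition 4.3 has the same Casimir as the solution. Since the square root is strictly concave, the convergence must be strong.

\begin{theorem}
Under assumptions (i) and (ii), for every compact interval $J\subset(0,\infty)$ and every $r>0$,
\[
\lim_{t\to\infty}\int_J\ \inf_{\theta\in\R}\Big\|\frac tN\,u(NX+\cdot\,,t)-\fu_X(\cdot+\theta)\Big\|_{W^{2,1}(-r,r)}dX=0,
\]
where $\fu_X$ is the travelling wave (2.10). In particular, if $J\subset(0,\frac32]$, then $\frac tNu(NX,t)$ and $\frac tNm(NX,t)$ converge to $X/3$ in $L^1(J)$.
\end{theorem}

\begin{proof}
It suffices to work along a subsequence as in Proposition 4.3. Take $\chi\in C_c(\R)$ with $\chi\ge0$, $\int\chi=1$, and $\chi>0$ on $[-r-1,r]$. Let $\chi_X$ be its convolution with the normalized characteristic function of $[0,\ell(X)]$. Then $\int\chi_Xf\,dy=\langle f\rangle$ for every $\ell(X)$-periodic $f$. Put
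\[
\delta_t(X)=\langle\sqrt{\fm_X}\rangle-\int\chi_X(y)\sqrt{\hat m(NX+y)}\,dy .
\]
These functions are bounded on $J$, by Proposition 4.1(c). By (4.11), for each $y$ the measures $\sqrt{\hat m(NX+y)}\,dX$ converge weakly to $d\Omega$. Hence (4.7) gives $\int_J\delta_t\,dX\to0$.

On the other hand, write $\fm=\fm_X(y+\theta)$ and expand the square. For almost every $X$, Proposition 4.3 gives
\[
\int\chi_X\,\frac{(\sqrt{\hat m}-\sqrt\fm)^2}{\sqrt\fm}\,dy=2\delta_t(X)+o(1).
\]
So $\liminf\delta_t\ge0$ almost everywhere, and therefore $\delta_t\to0$ in $L^1(J)$. By the Cauchy--Schwarz inequality,
\[
\int_J\inf_\theta\|\hat m(NX+\cdot)-\fm_X(\cdot+\theta)\|_{L^1(-r,r)}\,dX\to0 .
\]
Apply this on a larger interval $(-r',r')$ and convolve with $\frac12e^{-|y|}$. By Proposition 4.1(c) and the bound on $\|m\|_{L^1}$, the momentum outside that interval contributes $O(e^{r-r'})+o(1)$ to the norm in the theorem. Letting $r'\to\infty$ finishes the proof.
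\end{proof}

The next result covers the rest of the half line. For $x$ comparable to $t$, its first assertion follows from the peakon resolution of \cite{ET1}. What it adds is a small \emph{relative} error all the way down to the self-similar zone.

\begin{theorem}
Under assumptions (i) and (ii), there are discrete sets $\mathcal C(t)\subset\R$ such that
\[
u(x,t)=\frac xt\Big(e^{-\operatorname{dist}(x,\mathcal C(t))}+o(1)\Big)\qquad\text{as }t\to\infty,\ x/N\to\infty,
\]
and the gaps of $\mathcal C(t)$ near $x$ tend to infinity. If in addition $x/t\to0$, then for each fixed $\rho>1$,
\[
\#\big(\mathcal C(t)\cap[x,\rho x]\big)\sim\frac L\pi\sqrt{\frac t{2x}}\,\big(1-\rho^{-1/2}\big).\tag{4.13}
\]
\end{theorem}

\begin{proof}
Take $\Lambda=t/x$, so that $\Lambda=o(x^2)$, and put $v_n=\Lambda/\lambda_n$. Fix $\varepsilon>0$. There are $o(x)$ indices with $|v_n|\ge\varepsilon$. If also $|v_n-2|\ge\varepsilon$, then (3.9) gives $\psi_n(x+y)^2\le e^{-cx(1+|v_n|)}$ for bounded $y$. By (4.2), $\Lambda u(x+y)$ is therefore bounded. As in Proposition 4.1(c), $\hat m(x+\cdot)$ is nonnegative and bounded in $L^1$ on each bounded interval.

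Every limit of $\mu_{x+y}$ is carried by $\{0,2\}$, and the first moments converge. If $\fu(y)$ is the limiting mass at $2$, then $\Lambda u(x+y)\to\fu(y)$, and $G$ tends to $(1-zV)/(1-2z)$ with $V=2-2\fu$. Now (4.6), with $e_1=e_2=4$ and $e_3=0$, reads
\[
(1-\fu)\fm=0,\qquad\fu-\fu''=\fm,\qquad(\fu')^2=\fu^2 .
\]
By the last equation and (3.2), the measure $\fm\ge0$ is zero or a point mass. By the first, $\fu=0$ or $\fu=e^{-|y-\theta|}$ for some $\theta$.

Let $\mathcal C(t)$ be a maximal $1$-separated set of points $y\ge N$ at which $u>y/(2t)$ and $u$ attains its maximum over $[y-1,y+1]$. The description of the local limits gives the first two assertions.

For (4.13), let $\mathcal N$ be the set of $n$ with $x\le t/(2\lambda_n)\le\rho x$. By Proposition 3.1, $\#\mathcal N$ is asymptotic to the right side of (4.13). Also
\[
\#\mathcal N=\int\sum_{n\in\mathcal N}\lambda_n\psi_n(y)^2\,m(y)\,dy .
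\]
By (3.9), the part of this integral outside $[(1-\varepsilon)x,(\rho+\varepsilon)x]$ is $o(1)$. Inside this interval, remove the $\varepsilon$-neighbourhoods of the points of $\mathcal C(t)$. What remains of $\Lambda m$ has mass $o(1)$ on each unit interval. Since $\|\psi_n\|=1$, it contributes $o(\#\mathcal N)$.

On the neighbourhood of a point $y\in\mathcal C(t)$, the mass of $m$ is $(2+o(1))y/t$. The sum in the integrand is at most $(1+o(1))t/(2y)$ there. It is at least $(e^{-\varepsilon}-o(1))t/(2y)$ if $y\in[(1+\varepsilon)x,(\rho-\varepsilon)x]$. Thus, up to factors $1+O(\varepsilon)$, $\#\mathcal N$ lies between the numbers of points of $\mathcal C(t)$ in the smaller and in the larger interval. Varying the endpoints and letting $\varepsilon\to0$ gives (4.13).
\end{proof}

\begin{remark}
(a) The half line $x<0$ is described by applying these theorems to $-u(-x,t)$, with $L_-$ in place of $L_+$. If $L_+=0$, then $u=o(t^{-2/3})$ uniformly for $x\ge0$. Indeed, all $\lambda_n$ are then negative, and for $X\ge0$ the equilibrium measure is $0$, with $D<0$ on the negative axis. By Theorem 3.2(b) and (3.9), the terms of $2u=\sum\psi_n^2/\lambda_n$ with $|\lambda_n|\le rt^{2/3}$ are exponentially small, for every $r$.

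(b) The variable conjugate to $q$ in \cite{L1} is $p=m_0/q_\xi=\sqrt{m_0\,m(q,t)}$, which is twice the diagonal of the kernel of the Lax operator. Theorems 4.4 and 4.5 give $t^{1/3}p\to w_0'\,(w_0/2)^{1/3}$ in $L^1_{\rm loc}$ of the set where $0<w_0<L/\sqrt2$.

(c) Theorem 4.5 does not identify the phase $\theta$, and it allows at each time an exceptional set of $X$ of small measure. We do not treat solutions continued through wave breaking.
\end{remark}

\section*{Appendix}

\begin{propA}
Let $m$ be continuous and nonnegative on $[\xi,\infty)$, with $\int_\xi^\infty(1+x^2)m\,dx<\infty$, and put $l=\int_\xi^\infty\sqrt m\,dx$. As $\lambda\to+\infty$:

(a) $\log(|\varphi_+|+|\varphi_+'|)(\lambda,\xi)=o(\sqrt\lambda)$;

(b) $\Phi_+(\cdot,\xi)$ has $(l/\pi+o(1))\sqrt\lambda$ zeros in $(0,\lambda)$;

(c) both $\log\Phi_+(-\lambda,\xi)$ and $\log(|\varphi_+|+|\varphi_+'|)(-\lambda,\xi)$ equal $(l+o(1))\sqrt\lambda$.
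\end{propA}

\begin{proof}
Given $\varepsilon>0$, there is a positive $C^1$ function $a$, equal to $x^{-2}$ for large $x$, such that
\[
\int_\xi^\infty|a-\sqrt m|\,dx\le\int_\xi^\infty\frac{|a^2-m|}a\,dx<\varepsilon .
\]
To construct it, choose $r$ so that $\int_r^\infty(x^{-2}+x^2m)\,dx$ is small. On $[\xi,r]$ approximate $\sqrt m$ uniformly from above, and join the two pieces over a very short interval.

Put $\omega=1+\sqrt\lambda\,a$, and define Pr\"ufer variables by $\sqrt\omega\,\varphi_+=\rho\sin\vartheta$ and $\varphi_+'/\sqrt\omega=\rho\cos\vartheta$. Then (3.3) gives
\[
|\vartheta'-\omega|+|(\log\rho)'|\le2\,\frac{|\omega^2-\lambda m+\frac14|}\omega+\frac{|\omega'|}\omega\le2\sqrt\lambda\,\frac{|a^2-m|}a+4+\frac{|a'|}a .
\]
For large $\lambda$, the integral of the right side over $[\xi,\varepsilon\sqrt\lambda]$ is at most $7\varepsilon\sqrt\lambda$. Next,
\[
\lambda\int_{\varepsilon\sqrt\lambda}^\infty m\,dx\le\varepsilon^{-2}\int_{\varepsilon\sqrt\lambda}^\infty x^2m\,dx\to0 .
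\]
So by (3.4), $\Phi_+=1+o(1)$ and $\Phi_+'=o(1)$ on $[\varepsilon\sqrt\lambda,\infty)$. It follows that $\log\rho(\xi)=O(\varepsilon\sqrt\lambda)$, and that $\varphi_+(\lambda,\cdot)$ has $(l/\pi+O(\varepsilon))\sqrt\lambda$ zeros in $(\xi,\infty)$, with absolute implied constants. This proves (a), and (b) follows by Sturm's oscillation theorem.

All zeros of $\Phi_+(\cdot,\xi)$ are positive, so (b) and the product formula give the first part of (c). The second follows because $|\varphi_+'/\varphi_+|(-\lambda,\xi)\le\frac12+\lambda\int_\xi^\infty m\,dx$.
\end{proof}

\end{document}
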